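\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\def\sone{{\bf S}^1}
\def\tt{{\cal T}}
\def\ee{{\cal E}}
\def\ff{\mathfrak{F}}
\def\mm{{\cal M}}
\def\fk{{\cal F}^{(K)}}
\def\fl{{\cal F}^{(L)}}
\def\dk{\partial K}
\def\dl{\partial L}
\def\la{\langle}
\def\ra{\rangle}
\def\endofproof{{\rule{6pt}{6pt}}}
\def\ms{\medskip}
\def\bs{\bigskip}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}

\begin{center}
{\Large\sc Travelling times between two short arcs\\[3pt] determine a dispersing billiard}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\sc Abstract.}

\ms

\footnotesize
\noindent
We prove that a smooth planar Sinai billiard with finite horizon is determined, together with its torus, by the lengths of the
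billiard trajectories joining two arbitrarily short arcs. No analyticity, symmetry, genericity or separation of the scatterers is assumed.
It follows that finite disjoint unions of smooth strictly convex bodies in the plane are determined by their travelling times.
The plane was the remaining dimension for this question. The main tool is a unique continuation property of compositions of
reflections in $C^\infty$ curves, which carries information across trapped rays.

\normalsize

\section{Introduction}\label{sec1}

Let $K\subset\R^n$ be a compact obstacle with smooth boundary and connected complement, enclosed by a sphere $S_0$.
For $x,y\in S_0$ denote by $\tt_K(x,y)$ the set of lengths of the reflecting rays from $x$ to $y$ outside $K$.
Noakes and Stoyanov \cite{NS} proved that if two non-degenerate obstacles $K$ and $L$ have the same sets $\tt(x,y)$ for almost all
$(x,y)$, then their billiard flows are conjugate away from the trapped rays. They also showed how to reconstruct a union of two
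strictly convex bodies in the plane.

The question behind that work is whether $K=L$. Livshits' example (\cite{M}, Ch.~5) shows that the answer is negative in general.
It is positive for non-degenerate non-trapping obstacles \cite{St2}, and for finite disjoint unions of strictly convex bodies when
$n\geq3$ (\cite{NS1}, \cite{GNS2}). These proofs deform a ray that misses the obstacles into a given ray, and check that its
trajectories for $K$ and for $L$ never separate. In the plane the trapped rays disconnect the space of incoming rays, already for
two discs, and such a deformation is blocked.

Uniqueness for planar unions of strictly convex bodies was stated in \cite{NS2}. However, the proof in the arXiv version identifies
two trajectories for $L$: the one through a vector tangent to $\dk$, and the one with the same incoming data as the trajectory for $K$
through that vector. This presupposes that the conjugacy fixes the vector. The later paper \cite{GNS2} records the planar case as
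unknown. Uniqueness and reconstruction are available under additional conditions, for instance when no line meets three of the
bodies (\cite{NS3}, \cite{GNS1}; see also the discussion in \cite{GNS2}).

We obtain the planar case from a stronger theorem. In it the billiard is closed, and it is observed only along two short arcs.
By a {\it body} we mean a compact convex subset of $\R^2$ whose boundary is a $C^\infty$ curve of positive curvature.

\begin{definition}
A {\em Sinai table} is a locally finite union $K\subset\R^2$ of disjoint bodies, together with a lattice $\Lambda_K$ of translations
preserving $K$. We require {\em finite horizon}: the segments missing the interior of $K$ have bounded length. \endofproof
\end{definition}

Let $\fk_t$ be the billiard flow outside $K$. For a phase point $z=(p,v)$ and $\lambda\in\R^2$ put $z+\lambda=(p+\lambda,v)$.
Let $I$ and $J$ be smooth open arcs disjoint from $K$, possibly equal, each with a chosen unit normal field $\nu$. Set
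$$P_I=\{(x,u)\in I\times\sone:\la u,\nu\ra>0\},\qquad P_J=\{(y,v)\in J\times\sone:\la v,\nu\ra<0\}.$$

\begin{definition}\label{def2}
For $(x,y)\in I\times J$, the set $\tt_K(x,y)$ of {\em travelling times} consists of all $t>0$ such that
$\fk_t(x,u)\in(y,v)+\Lambda_K$ for some $(x,u)\in P_I$ and $(y,v)\in P_J$. \endofproof
\end{definition}

These are the lengths of the billiard trajectories from $x$ to $y$ on the torus $\R^2/\Lambda_K$. They form an unlabelled set of
numbers. Directions, numbers of reflections and homotopy classes are not part of the data. The sides of the arcs have to be
specified, since otherwise a table could not be told from its mirror image in a line containing $I$ and $J$.

Our main result is the following.

\begin{theorem}\label{thm1}
Let $K$ and $L$ be Sinai tables, and let the arcs $I$ and $J$ be disjoint from $K\cup L$. If $\tt_K(x,y)=\tt_L(x,y)$ for almost all
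$(x,y)\in I\times J$, then $K=L$ and $\Lambda_K=\Lambda_L$.
\end{theorem}

The same argument settles the exterior problem.

\begin{corollary}\label{cor1}
Let each of $K$ and $L$ be a finite disjoint union of bodies in $\R^2$, enclosed by a circle $S_0$. If $\tt_K(x,y)=\tt_L(x,y)$ for
almost all $(x,y)\in S_0\times S_0$, then $K=L$.
\end{corollary}

Theorem \ref{thm1} is a billiard counterpart of two developments in Riemannian lens rigidity: partial data \cite{SUV} and hyperbolic
trapped sets \cite{G}. The closest rigidity results for dispersing billiards use periodic orbits all over the table. They concern the marked length spectrum of
analytic open billiards with symmetries \cite{DKL}, and an enriched marked length spectrum of Sinai billiards \cite{FL}.

The difficulty is that every ray visiting a remote part of the table may be reflected many times by unknown curves. In general a
thin beam of rays does not determine the mirrors that it meets.

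\begin{example}\label{ex1}
Let a beam be reflected successively by two flat mirrors whose lines cross at a point $o$. Rotating both mirrors slightly about $o$
changes neither the outgoing rays nor their lengths. \endofproof
\end{example}

We do not try to classify such coincidences. Instead we study the set $G$ of phase points at which the conjugacy between the two
flows is the identity. A composition of reflections in $C^\infty$ curves need not be analytic. Nevertheless it cannot stop being the
identity across an arbitrary curve of rays: this can only happen across the rays through a fixed point of one of the mirrors
(Lemma \ref{lem4}). Applied to the past, this makes the boundary of $G$ consist of diverging fronts. Applied to the future, it makes
the same boundary consist of converging fronts. Hence there is no boundary. Only one time direction is used at each step, and this is
what allows us to cross rays that are trapped in the other direction.

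The recovery of directions from travelling times (Lemma \ref{lem3}) is the idea of \cite{NS}. The facts about trapped rays
(Lemma \ref{lem2}) come from Sinai's theory \cite{Si}, \cite{CM}. The unique continuation lemma appears to be new. Its proof uses
Abel's method of eliminating unknown functions, familiar from web geometry \cite{PP}, and the substitution behind Tougeron's implicit
function theorem \cite{T}.

Our proof is not constructive. It needs a flat metric, $C^\infty$ boundaries and convexity of both obstacles. In particular we do not
decide whether every smooth obstacle whose trapped set has measure zero is determined by its travelling times.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

The main step is to show that a table is determined by the returns of its flow to any open subset of phase space.

\begin{theorem}\label{thm2}
Let $K$ and $L$ be Sinai tables, and let $U$ be a non-empty open subset of $(\R^2\setminus(K\cup L))\times\sone$. Suppose that for all
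$z,z'\in U$ and $t\in\R$,
\begin{equation}\label{ret}
\fk_t(z)\in z'+\Lambda_K\quad\Longleftrightarrow\quad\fl_t(z)\in z'+\Lambda_L .
\end{equation}
Then $K=L$ and $\Lambda_K=\Lambda_L$.
\end{theorem}

In particular, if the flows on the two tori have a time preserving conjugacy which is the identity on some open set, then the tables
coincide.

We first recall some standard facts (\cite{CM}, Ch.~2--3). With incoming and reflected vectors identified, the flow $\fk_t$ is
continuous, also at rays tangent to $\dk$. It is smooth along pieces of trajectory without tangencies, provided their endpoints are
not on $\dk$. A {\it cross-section} is a surface in $(\R^2\setminus K)\times\sone$ transversal to the flow. On its tangent plane at
$(p,v)$ we use the linear coordinates
$$\xi=\la dp,v^\perp\ra,\qquad\eta=\la dv,v^\perp\ra .$$
A free flight of length $t$ maps $(\xi,\eta)$ to $(\xi+t\eta,\eta)$. A reflection with angle of incidence $\varphi$, at a point of
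curvature $\kappa>0$, maps it to $-(\xi,\eta+2\kappa\xi/\cos\varphi)$. Therefore, as long as no tangency intervenes,
\begin{equation}\label{cone}
\xi=0\neq\eta\ \mbox{ at one time}\quad\Longrightarrow\quad\xi\eta>0\ \mbox{ later, and }\ \xi\eta<0\ \mbox{ earlier.}
\end{equation}
A smooth arc in a cross-section is called {\it diverging} if $\xi\eta>0$ along it, and {\it converging} if $\xi\eta<0$. These notions
do not depend on the obstacle. Diverging arcs are transversal to converging ones.

\begin{lemma}\label{lem1}
The points of a cross-section whose trajectories are tangent to $\dk$ at some negative (positive) time lie on countably many diverging
(converging) arcs.
\end{lemma}

\noindent
{\bf Proof:} Consider the tangency nearest to time $0$. The tangent lines to $\dk$ at neighbouring points form a smooth family, with
$\xi=0\neq\eta$ at the point of tangency. Transport this family to the cross-section and use (\ref{cone}). Countably many such
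families suffice. \endofproof

\ms

We say that $z$ {\it visits} an open set $U\subset(\R^2\setminus K)\times\sone$ at time $t$ if $\fk_t(z)\in U+\Lambda_K$. The next lemma
is derived from Sinai's theory in the Appendix.

\begin{lemma}\label{lem2}
Let $K$ be a Sinai table, $T$ a cross-section and $U\neq\emptyset$ an open set as above.
\begin{enumerate}
\item[{\rm(a)}] Every diverging arc in $T$ contains a point that visits $U$ at arbitrarily large positive times. The same holds for
converging arcs and negative times.
\item[{\rm(b)}] Every compact connected subset of $T$ with more than one point contains a point that visits $U$.
\end{enumerate}
\end{lemma}

Travelling times determine directions. We need this both for Sinai tables and for the setting of Corollary \ref{cor1}. In the latter
we put $\Lambda_K=\Lambda_L=\{0\}$ and $I=J=S_0$, with $\nu$ the inward normal.

\begin{lemma}\label{lem3}
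Suppose that $\tt_K(x,y)=\tt_L(x,y)$ for almost all $(x,y)\in I\times J$. Then for all $z\in P_I$, $z'\in P_J$ and $t>0$ the
equivalence {\rm(\ref{ret})} holds.
\end{lemma}

\noindent
{\bf Proof:} Let $\fk_t(z)=z'+\lambda$ with $\lambda\in\Lambda_K$. Trajectories starting in $P_I$ near $z$ also cross $P_J+\lambda$, at a
point and time depending continuously on the initial point. So it is enough to treat a dense set of initial points. By
Lemma \ref{lem1} we may assume that there are no tangencies up to time $t$.

By (\ref{cone}), the map taking an initial vector to the pair of endpoints $(x,y)\in I\times J$ is then a local diffeomorphism. Thus the
length is a smooth function $f(x,y)$ on an open set $W\subset I\times J$. The first variation formula gives
$df=\la v,dy\ra-\la u,dx\ra$, where $u$ and $v$ are the initial and final directions. Since the sides are prescribed, $df$ determines $u$
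and $v$.

In the same way, the trajectories for $L$ without tangencies give countably many smooth functions $g_j$ on open subsets of $I\times J$.
The trajectories with exactly one tangency form countably many smooth one-parameter families. Those with two or more are countable,
by Lemma \ref{lem1} applied between two consecutive tangencies. Hence the pairs $(x,y)$ joined by a trajectory with a tangency form a
null set.

It follows that at almost every point of $W$ we have $f=g_j$ for some $j$. Moreover $df=dg_j$ almost everywhere on $\{f=g_j\}$. At such
a point the two trajectories have the same length and the same initial and final directions. This proves one implication in
(\ref{ret}), and the other is symmetric. \endofproof

\ms

We now come to unique continuation. For the rest of this section and in \S\ref{sec3}, $T$ denotes a cross-section of the form
\begin{equation}\label{sect}
T=\{(p_0+s\,v_0^\perp,v):\ (s,v)\mbox{ in a small open neighbourhood of }(0,v_0)\},
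\end{equation}
where $p_0\notin K\cup L$. An open set $G\subset T$ is {\it regular} if it is the interior of its closure. Its boundary $\Gamma$ in $T$
is then nowhere dense. Every point of $\Gamma$ is a limit of points of $G$, and also of points outside $\overline G$. Consequently:

\ms

\noindent
$(*)$ {\it If near one of its points $\Gamma$ is contained in a smooth open arc, then near that point it coincides with the arc.}

\ms

Indeed, one side of the arc must lie in $G$ and the other outside $\overline G$.

\begin{lemma}\label{lem4}
Let $t_0\in\R$. Suppose that for $z\in T$ the trajectories $\fk_t(z)$ and $\fl_t(z)$, for $t$ between $0$ and $t_0$, have no
tangencies and no reflection at time $t_0$. List the reflection points of both as smooth functions $q_1(z),\ldots,q_N(z)$. Let
$\Gamma\neq\emptyset$ be the boundary of a regular open set $G\subset T$, and assume that
\begin{equation}\label{nc}
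\begin{array}{c}
\mbox{for every $j$ and every open $V\subset T$ meeting $\Gamma$,}\\
\mbox{the closure of $q_j(\Gamma\cap V)$ contains an arc.}
\end{array}
\end{equation}
If $\fk_{t_0}(z)=\fl_{t_0}(z)+c$ on $G$ for a constant $c\in\R^2$, then the same identity holds on some open set meeting $\Gamma$.
\end{lemma}

This is proved in \S\ref{sec3}. Condition (\ref{nc}) cannot be dropped, as one sees from two mirrors that agree on one side of a point
only.

\ms

Assume now the hypotheses of Theorem \ref{thm2}. Shrinking $U$, we may assume that it is connected, and that for each of the two
lattices the translates of $U$ are disjoint. Let $D$ be the component of $\R^2\setminus(K\cup L)$ over which $U$ lies, and set
$X=D\times\sone$.

Call $z\in X$ {\it good} if there exist $t\in\R$ and $w\in U$ such that
\begin{equation}\label{good}
\fk_t(z)\in w+\Lambda_K\quad\mbox{and}\quad\fl_t(z)\in w+\Lambda_L .
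\end{equation}
By (\ref{ret}), if $z$ is good, then (\ref{good}) holds at {\it every} time $t$ at which $z$ visits $U$. Goodness can therefore be
tested at any one visit, in the past or in the future. If $z_0$ visits $U$ at time $t_0$, then so do all nearby points. By continuity
of the flows, the set of good points is closed near $z_0$.

Let $G$ be the interior of the closure in $X$ of the set of good points, and let $\Gamma$ be its boundary in $X$. Then $U\subset G$. The
set of good points is invariant under free motion within $D$. So for each cross-section $T\subset X$ of the form (\ref{sect}), the set
$G\cap T$ is regular and has boundary $\Gamma\cap T$.

\begin{lemma}\label{lem5}
Let $V\subset T$ be open, and suppose that some point of $\Gamma\cap V$ visits $U$ at a negative time. Then there is an open set
$V'\subset V$ such that $\Gamma\cap V'$ contains a diverging arc but no converging arc. The same holds for positive times, with the
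words `diverging' and `converging' interchanged.
\end{lemma}

\noindent
{\bf Proof:} Let $z_0\in\Gamma\cap V$ visit $U$ at time $t_0<0$. Since $z_0$ is a limit of good points, it is good. After shrinking $V$
about $z_0$ we have
$$\fk_{t_0}(V)\subset U+\lambda,\qquad\fl_{t_0}(V)\subset U+\mu$$
for some $\lambda\in\Lambda_K$ and $\mu\in\Lambda_L$. A point $z\in V$ is good precisely when
\begin{equation}\label{id}
\fk_{t_0}(z)=\fl_{t_0}(z)+\lambda-\mu .
\end{equation}
In particular (\ref{id}) holds on $G\cap V$.

{\it Case 1.} For every point of $\Gamma\cap V$, one of its two trajectories has a tangency during $(t_0,0)$. By Lemma \ref{lem1} and
Baire's theorem, some non-empty relatively open part of $\Gamma\cap V$ lies on a single diverging arc. By $(*)$ there is an open
$V'\subset V$ for which $\Gamma\cap V'$ is a diverging arc.

{\it Case 2.} For some point of $\Gamma\cap V$ neither trajectory has such a tangency. Shrink $V$ about this point, so that the
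reflection points $q_j$ are smooth on $V$. If (\ref{nc}) held in $V$, Lemma \ref{lem4} would give an open set of good points meeting
$\Gamma$. That is impossible, since such a set is contained in $G$.

Hence there are $j$ and an open $V'\subset V$ meeting $\Gamma$ such that $q_j(\Gamma\cap V')$ is nowhere dense in the corresponding
boundary curve. Let $r$ be the arc length parameter of $q_j$. The reflection is transversal, so $dr\neq0$. The level curves of $r$
consist of rays issuing from a fixed point in the past, so by (\ref{cone}) they are diverging. Shrink $V'$ to a rectangle in
coordinates $(r,\theta)$ that still meets $\Gamma$, and let $C$ be the closure of $r(\Gamma\cap V')$.

Each strip of $V'$ over a complementary interval of $C$ misses $\Gamma$. It therefore lies in $G$ or outside $\overline G$. These strips
are dense in $V'$ and $G$ is regular, so $G\cap V'$ and $\Gamma\cap V'$ are unions of level curves of $r$. Thus $\Gamma\cap V'$ contains a
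diverging arc. It contains no converging arc, because $r$ maps such an arc onto an interval, whereas $C$ is nowhere dense.

The proof for positive times is the same. \endofproof

\bs

\noindent
{\bf Proof of Theorem \ref{thm2}:} We first show that $\Gamma=\emptyset$. If not, choose a cross-section $T\subset X$ of the form
(\ref{sect}) through a point of $\Gamma$. Then $\Gamma$ separates a small disc in $T$ centred at that point. A compact totally
disconnected set cannot separate a disc (\cite{HW}, Ch.~IV), so $\Gamma\cap T$ contains a compact connected set with more than one point.
By Lemma \ref{lem2}(b), some point of $\Gamma\cap T$ visits $U$. As $U$ is open, the time of the visit can be taken non-zero. Suppose that it
is negative, the other case being symmetric.

Lemma \ref{lem5} gives an open set $V'$ such that $\Gamma\cap V'$ contains a diverging arc but no converging arc. By
Lemma \ref{lem2}(a), some point of this diverging arc visits $U$ at a positive time. Applying Lemma \ref{lem5} to $V'$ for positive
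times, we find a converging arc in $\Gamma\cap V'$. This is a contradiction.

So $\Gamma=\emptyset$, and $G=X$ because $X$ is connected. Hence every point of $X$ that visits $U$ is good.

Next we show that $\partial D\subset L$. Suppose that $p\in\partial D\setminus L$. Then $p\in\dk$, and near $p$ the domain $D$ is the
exterior of $K$. By Lemma \ref{lem2}(a) we can choose $z\in X$ which visits $U$ and which is about to hit $\dk$ transversally near $p$.
Let $z'=\fk_\epsilon(z)\in X$ be a point of its trajectory just after the reflection. Both $z$ and $z'$ visit $U$, so both are good.
Applying (\ref{good}) to the same visit of each, we get $z'\in\fl_\epsilon(z)+\Lambda_L$. But $\fl_\epsilon(z)$ has the same direction as
$z$, and $z'$ does not. This contradiction proves that $\partial D\subset L$.

The hypothesis (\ref{ret}) is symmetric in $K$ and $L$, so also $\partial D\subset K$. Thus $D$ is open and closed in each of the
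connected sets $\R^2\setminus K$ and $\R^2\setminus L$. Therefore $K=L$.

Finally let $z\in U$ and $\lambda\in\Lambda_K$. The point $z+\lambda\in X$ visits $U$ at time $0$, so it is good. By (\ref{good}),
$\lambda\in\Lambda_L$. By symmetry $\Lambda_K=\Lambda_L$. \endofproof

\bs

\noindent
{\bf Proof of Theorem \ref{thm1}:} Let $z,z'\in P_I$ and $\fk_t(z)\in z'+\Lambda_K$. Suppose first that $\fk_s(z)\in w+\Lambda_K$ for some
$w\in P_J$ and some $s>\max\{0,t\}$. Lemma \ref{lem3}, applied to $z$ and to $z'$, gives
$$\fl_s(z)\in w+\Lambda_L,\qquad\fl_{s-t}(z')\in w+\Lambda_L .$$
Hence $\fl_t(z)\in z'+\Lambda_L$.

By Lemma \ref{lem2}(a), applied to a thin flow box about $P_J$, the points of $P_I$ with arbitrarily late crossings of
$P_J+\Lambda_K$ are dense. The crossing at $z'$ is transversal, so by continuity the conclusion extends to all $z$. Interchanging $K$
and $L$, we obtain (\ref{ret}) for all $z,z'\in P_I$ and $t\in\R$. It then holds on a thin flow box $U$ about a small open subset of
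$P_I$, and Theorem \ref{thm2} applies. \endofproof

\section{Unique Continuation for Reflected Rays}\label{sec3}

Here we prove Lemma \ref{lem4}. Convexity plays no part in this section. We build an algebra of functions, one mirror at a time, in
which vanishing to infinite order along $\Gamma$ forces vanishing near generic points of $\Gamma$.

Shrinking $T$ about a point of $\Gamma$, we may assume the following for each $j$. In suitable Cartesian coordinates the mirror containing
$q_j(T)$ is a graph, and the lines meeting it at the points $q_j(z)$ are not vertical. As coordinates $z_1,z_2$ on $T$ we take $s$ and
the slope of $v$ relative to $v_0$.

It is convenient to fix a notion of germ at a `generic point' of $\Gamma$. By Zorn's lemma there is a maximal family $\ff$ of open
subsets of $T$ such that every finite intersection of its members meets $\Gamma$. By maximality, $\ff$ is closed under finite
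intersections. Also, an open set $V_1$ fails to be in $\ff$ only if $V_1\cap V'\cap\Gamma=\emptyset$ for some $V'\in\ff$. This gives:

\ms

\noindent
$(**)$ {\it If $V\in\ff$ and the open sets $V_1,V_2$ together cover a dense subset of $V\cap\Gamma$, then $V_1\in\ff$ or $V_2\in\ff$.}

\ms

In particular, an open set containing a dense subset of $V\cap\Gamma$ belongs to $\ff$.

A {\it germ} is a real $C^\infty$ function on a member of $\ff$, two functions being identified if they agree on a member of $\ff$.
Germs form a real algebra $\ee$ without non-zero nilpotents. A germ is {\it flat} if it vanishes with all its derivatives on
$\Gamma\cap V$ for some $V\in\ff$. Flat germs form an ideal, which is closed under differentiation.

\begin{lemma}\label{lem6}
Let $g\in\ee$ be non-flat. Then $g$ is not a zero divisor, and every flat germ is the product of $g$ and a flat germ.
\end{lemma}

\noindent
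{\bf Proof:} Let $g$ be defined on $V\in\ff$. Let $V_1\subset V$ be the open set of points near which one of the following holds:
\begin{itemize}
\item $g\neq0$;
\item $\Gamma=\{\sigma=0\}$ and $g=\sigma^ku$, where $\sigma,u$ are smooth, $d\sigma\neq0$, $u\neq0$ and $k\geq1$.
\end{itemize}
Let $V_2$ be the complement in $V$ of the closure of $V_1\cap\Gamma$.

We claim that all derivatives of $g$ vanish on $\Gamma\cap V_2$. Otherwise let $k\geq0$ be the least order of a derivative that does not
vanish identically there, and let $z\in\Gamma\cap V_2$ be a point where it is non-zero. If $k=0$, then $z\in V_1$. If $k\geq1$, some
derivative $\sigma$ of order $k-1$ vanishes on $\Gamma\cap V_2$ and has $d\sigma(z)\neq0$. By $(*)$ we have $\Gamma=\{\sigma=0\}$ near $z$.
Taylor's formula gives $g=\sigma^ku$ with $u(z)\neq0$, so again $z\in V_1$. This contradicts the definition of $V_2$.

Since $g$ is not flat, $V_2\notin\ff$, and so $V_1\in\ff$ by $(**)$. On $V_1$ the zeros of $g$ lie in the nowhere dense set $\Gamma$, so
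$g$ is not a zero divisor. A function vanishing to infinite order along $\{\sigma=0\}$ can be divided by $\sigma^ku$, and the quotient
again vanishes to infinite order. \endofproof

\begin{definition}
A subalgebra $R\subset\ee$ containing the constants is {\em quasi-analytic} if $0$ is its only flat element. We write $\overline R$ for
the set of germs that are roots of non-zero polynomials with coefficients in $R$. A quasi-analytic algebra is {\em admissible} if
$R=\overline R$ and $R$ is closed under $\partial/\partial z_1$ and $\partial/\partial z_2$. \endofproof
\end{definition}

\begin{lemma}\label{lem7}
Let $R$ be quasi-analytic. Then $\overline R$ is a quasi-analytic algebra, and it contains every germ that is algebraic over it. If the
partial derivatives of the elements of $R$ lie in $\overline R$, then $\overline R$ is admissible.
\end{lemma}

\noindent
{\bf Proof:} By Lemma \ref{lem6}, non-zero elements of $R$ are not zero divisors in $\ee$. So $\ee$ embeds in its localisation at these
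elements, which is an algebra over the field of fractions of $R$. The algebraic elements form a subalgebra, hence $\overline R$ is an
algebra.

Let $g\in\overline R$ be flat. An equation for $g$ can be written as $g^k(a+gh)=0$, with $0\neq a\in R$ and $h\in\ee$. The factor $a+gh$
is not flat, so $g^k=0$, and $g=0$. Thus $\overline R$ is quasi-analytic, and in particular it is an integral domain. The next
assertion is the transitivity of algebraic extensions.

For the last assertion let $g\in\overline R$, and let $Q$ be a non-zero polynomial over $R$ of least degree with $Q(g)=0$. Then
$Q'(g)$ is a non-zero element of $\overline R$. For a partial derivative $\partial$ we have
$$Q'(g)\,\partial g=-(\partial Q)(g),$$
where $\partial Q$ is obtained by differentiating the coefficients. The right-hand side is in $\overline R$. So $\partial g$ is algebraic
over $\overline R$, and belongs to $\overline R$. \endofproof

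\ms

The next lemma adds one mirror $y=f(x)$, which is met by the lines $y=mx+b$.

\begin{lemma}\label{lem8}
Let $m,b,x$ be smooth functions on $T$ with $dm\wedge db\neq0$. Let $f$ be a smooth function of one variable such that
$$f(x)=mx+b,\qquad f'(x)\neq m\qquad\mbox{on }T.$$
Assume that the closure of $x(\Gamma\cap V)$ contains an interval for every open $V$ meeting $\Gamma$. If $R$ is an admissible algebra
containing $m$ and $b$, then some admissible algebra contains $R$ and all the germs $a(x)$ with $a$ smooth.
\end{lemma}

\noindent
{\bf Proof:} Differentiating $f(x)=mx+b$ gives
\begin{equation}\label{dx}
(f'(x)-m)\,dx=db+x\,dm .
\end{equation}
In particular $dx\neq0$. We use the assumption on $x$ in the following form. For every open $V$ meeting $\Gamma$, there is a point
$z\in\Gamma\cap V$ such that $x(\Gamma\cap V)$ is dense in a neighbourhood of $x(z)$.

\ms

{\it Step 1: $R[x]$ is quasi-analytic.} If no non-zero polynomial $Q$ over $R$ makes $Q(x)$ flat, there is nothing to prove. Otherwise
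take such a $Q$ of least degree. We will show that $x\in R$, so that $R[x]=R$.

The degree of $Q$ is positive, and $Q'(x)$ is not flat. By Lemma \ref{lem6}, $Q(x)=Q'(x)^2e$ for a flat germ $e$. Taylor's formula gives
$$Q\big(x+Q'(x)w\big)=Q'(x)^2\,\big(e+w+w^2B(w)\big),$$
where $B$ is a polynomial with coefficients in $\ee$. Near $\Gamma$, where $e$ vanishes, the implicit function theorem provides a smooth
solution $w$ of $e+w+w^2B(w)=0$ with $w=0$ on $\Gamma$. This germ is flat, since $w=-e/(1+wB(w))$. Thus
$$\tilde x=x+Q'(x)w$$
is a root of $Q$. Hence $\tilde x\in\overline R=R$, and $\tilde x-x$ is flat.

Put $y=f(x)=mx+b$ and $\tilde y=m\tilde x+b\in R$. Then $\tilde y-y$ is flat and $dx\wedge dy=0$. So the coefficient of
$d\tilde x\wedge d\tilde y$ is a flat element of $R$, and therefore vanishes. Choose $V_0\in\ff$ on which all these relations hold.

At points of $\Gamma\cap V_0$ we have $d\tilde x=dx\neq0$. Each such point therefore has arbitrarily small neighbourhoods $V$ on which
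$\tilde y=\tilde f(\tilde x)$ for a smooth function $\tilde f$. On $\Gamma\cap V$ we have $(\tilde x,\tilde y)=(x,y)$, so $\tilde f=f$ on
$x(\Gamma\cap V)$. Hence, for some $z\in\Gamma\cap V$, the functions $\tilde f$ and $f$ agree near $x(z)$. Near $z$ we then have
$f(\tilde x)=m\tilde x+b$. Since $f'(x)\neq m$, this equation has a locally unique solution, and so $\tilde x=x$ near $z$.

The points $z$ so obtained are dense in $\Gamma\cap V_0$. By $(**)$, $x=\tilde x$ as germs, and thus $x\in R$.

\ms

{\it Step 2: adding smooth functions of $x$.} Let $R'$ be the algebra of finite sums
\begin{equation}\label{sum}
P=a_1(x)\,c_1+\cdots+a_k(x)\,c_k ,
\end{equation}
where the $a_i$ are smooth and $c_i\in R[x]$. We show that $R'$ is quasi-analytic.

Define a vector field $Y$ on $T$ by
$$(Yg)\,dz_1\wedge dz_2=(db+x\,dm)\wedge dg .$$
By (\ref{dx}), $Y$ has no zeros and $Yx=0$. Its coefficients belong to $R[x]$. Since $R$ is closed under differentiation, $Y$ maps
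$R[x]$ into itself.

Suppose that the germ $P$ in (\ref{sum}) is flat. We prove that $P=0$ by induction on $k$, the case $k=0$ being trivial. We may assume
that $c_k\neq0$. Then $c_k$ is not flat, by Step 1. The germ
$$c_k\,YP-P\,Yc_k=\sum_{i<k}a_i(x)\,\big(c_k\,Yc_i-c_i\,Yc_k\big)$$
is flat and has the form (\ref{sum}) with $k-1$ terms. By induction it is zero. By Lemma \ref{lem6} we can write $P=c_kh$ with $h$ flat.
Then $c_k^2\,Yh=0$, and so $Yh=0$.

Choose $V_0\in\ff$ on which $Yh=0$ and such that $h=0$ on $\Gamma\cap V_0$. On arbitrarily small neighbourhoods $V$ of each point of
$\Gamma\cap V_0$, the function $h$ is a smooth function of $x$, which vanishes on $x(\Gamma\cap V)$. So $h$ vanishes near some point of
$\Gamma\cap V$. By $(**)$ we get $h=0$, and hence $P=0$.

\ms

{\it Step 3.} The germ $f'(x)-m$ is a non-zero element of $R'$. By (\ref{dx}), the partial derivatives of $x$ therefore lie in
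$\overline{R'}$. So do those of every element of $R'$. By Lemma \ref{lem7}, $\overline{R'}$ is admissible. \endofproof

\bs

\noindent
{\bf Proof of Lemma \ref{lem4}:} The polynomials in $z_1,z_2$ form a quasi-analytic algebra. By Lemma \ref{lem7} its algebraic closure
in $\ee$ is admissible. It contains the coordinates of the initial point $p$ and of the initial unit direction $v$.

Suppose that an admissible algebra $R$ contains the coordinates of the initial point and of the direction of some segment of one of the
two trajectories, and that this segment ends at the reflection point $q_j$. In the Cartesian coordinates chosen for $q_j$, the mirror is
$y=f(x)$ and the segment lies on the line $y=mx+b$, where $m,b\in R$. Transversal reflections are local diffeomorphisms of the space of
lines, so $dm\wedge db\neq0$.

Write $q_j=(x,f(x))$. By transversality and (\ref{nc}), Lemma \ref{lem8} applies. It gives a larger admissible algebra containing $x$,
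$f(x)$ and $f'(x)$. The length of the segment and the reflected direction are algebraic in these germs and the previous ones, so the new
algebra contains them too.

Apply this step to the reflections for $K$ in order, and then to those for $L$. We obtain one admissible algebra containing all the
reflection points, directions and lengths. Hence it contains the four components of
$$\fk_{t_0}(z)-\big(\fl_{t_0}(z)+c\big).$$
These are smooth functions vanishing on the open set $G$, so they vanish to infinite order on $\Gamma\subset\overline G$. By
quasi-analyticity they vanish on a member of $\ff$, which is an open set meeting $\Gamma$. \endofproof

\section{Finitely Many Strictly Convex Components}\label{sec4}

We reduce the exterior problem to Theorem \ref{thm2} by surrounding both obstacles with the same known scatterers.

\ms

\noindent
{\bf Proof of Corollary \ref{cor1}:} Let $O$ be the closed disc bounded by $S_0$. Let $B_0$ be the union of the discs of radius $0.45$
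centred at the points of a triangular lattice $\Lambda_0$ of unit spacing. This is a Sinai table, since $\sqrt3/4<0.45<1/2$.

Put $\Lambda=N\Lambda_0$, where $N$ is a large integer. Let $B$ be obtained from $B_0$ by deleting the discs that meet $O+\Lambda$. If $N$
is large enough, the translates of $O$ are disjoint, and every sufficiently long segment contains a part which stays away from the
deleted discs and is longer than the horizon of $B_0$. Hence
$$K'=(K+\Lambda)\cup B\qquad\mbox{and}\qquad L'=(L+\Lambda)\cup B$$
are Sinai tables with lattice $\Lambda$.

By Lemma \ref{lem3}, a ray entering $O$ leaves it for $K$ if and only if it does so for $L$. In that case it leaves at the same time,
at the same point and in the same direction. Outside $O+\Lambda$ the two tables coincide. So the trajectories for $K'$ and $L'$ of a point
outside $O+\Lambda$ agree whenever either of them is outside $O+\Lambda$. Thus (\ref{ret}) holds for $K'$ and $L'$, with $U$ the set of all
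unit vectors over a small disc disjoint from $B\cup(O+\Lambda)$. Theorem \ref{thm2} gives $K'=L'$, and therefore $K=L$. \endofproof

\ms

The proof uses the travelling times only through the conclusion of Lemma \ref{lem3}. That conclusion also holds when $K$ and $L$ have
almost the same scattering length spectrum (\cite{St1}; see \cite{NS2}, \S1). So Corollary \ref{cor1} remains true with sojourn times
in place of travelling times.

\section{Appendix}\label{sec5}

Let $\mm$ be the collision space of the billiard on $(\R^2\setminus K)/\Lambda_K$, with the usual coordinates $(r,\varphi)$. We use stable
and unstable curves and manifolds in the sense of \cite{CM}, Ch.~4. The slopes of unstable curves lie in a fixed compact subset of
$(0,\infty)$, and those of stable curves in a fixed compact subset of $(-\infty,0)$. After sufficiently many collisions, the smooth
pieces of the image of a compact diverging arc are unstable curves. We need the following results, due to Sinai \cite{Si}. Both hold
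also with time reversed and with `stable' and `unstable' interchanged.

\begin{proposition}\label{prop1}
Let $K$ be a Sinai table.
\begin{enumerate}
\item[{\rm(a)}] Almost every point of every unstable curve has a dense forward orbit in $\mm$.
\item[{\rm(b)}] Let $\zeta\in\mm$ have no tangency in its forward orbit, and let $A>0$. Then $\zeta$ has a neighbourhood in which every
unstable curve $W$, of length $|W|$, has the following property. For a subset of $W$ of positive length, the stable manifold through
each point extends a distance at least $A|W|$ on both sides of that point.
\end{enumerate}
\end{proposition}

Part (a) combines ergodicity with the existence and absolute continuity of stable manifolds (\cite{CM}, Ch.~5 and 6). Part (b) is a weak
form of Sinai's fundamental theorem (\cite{CM}, \S5.13). Stable manifolds contract under forward iteration. So if one point of a stable
manifold has a dense forward orbit, then all its points do.

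\ms

\noindent
{\bf Proof of Lemma \ref{lem2}:} The points of $\mm$ whose next free flight meets $U+\Lambda_K$ contain a non-empty open set. So a point
with a dense forward (backward) orbit visits $U$ at arbitrarily large positive (negative) times.

\ms

(a) By Lemma \ref{lem1} and transversality, only countably many points of a diverging arc have a tangency in the future. A small part
of the arc near any other point is therefore mapped, after finitely many collisions, onto an unstable curve. Now apply
Proposition \ref{prop1}(a). Converging arcs are treated by reversing time.

\ms

(b) Let $C\subset T$ be compact and connected, with more than one point. Suppose first that the trajectory of every point of $C$ has a
tangency. By Lemma \ref{lem1} and Baire's theorem, some non-empty relatively open subset of $C$ lies on a single diverging or converging
arc. Every such subset of $C$ contains a compact connected set with more than one point. So $C$ contains a diverging or converging arc,
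and (a) applies.

Otherwise choose $z\in C$ whose trajectory has no tangency. Passing to the next collision identifies a neighbourhood of $z$ in $T$ with a
neighbourhood of a point $\zeta\in\mm$. Fix a large $A$ and let $\delta>0$ be small. On a straight line through $\zeta$ with slope in the
interior of the unstable cone, consider the two segments whose points are at distance between $\delta$ and $2\delta$ from $\zeta$.

By Proposition \ref{prop1}, each of these segments is crossed by a stable manifold which extends at least $A\delta$ on both sides, and all
of whose points have dense forward orbits. These two manifolds are decreasing graphs, one passing above $\zeta$ and one below. Reversing
time, we likewise obtain two unstable manifolds, all of whose points have dense backward orbits. They are increasing graphs, one passing
above $\zeta$ and one below.

The slopes are bounded away from $0$ and $\infty$. So if $A$ is large enough, independently of $\delta$, the points lying below both upper
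graphs and above both lower graphs form an open neighbourhood of $\zeta$ of diameter $O(\delta)$. Its boundary is contained in the four
manifolds. For small $\delta$ this neighbourhood does not contain all of $C$. Since $C$ is connected, it meets the boundary, and any point
of the intersection visits $U$. \endofproof

\end{document}
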